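# Almost conformally flat metrics on $S^2\times S^2$: a short proof of LeBrun's theorem on the Weyl functional

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit conformal structures on $S^2\times S^2$ whose Weyl curvature tends to zero in $L^2$, by capping off the cusps of one right-angled hyperbolic polyhedron and reflecting in its facets. Taking connected sums gives an elementary proof of LeBrun's theorem that Gursky's inequality fails on $m(S^2\times S^2)$ and $m\mathbb{CP}_2\#n\overline{\mathbb{CP}}_2$. It also removes the assumption that $m$ is large and gives the optimal range of $(m,n)$, apart from the single undecided pair $(1,1)$.

## 1. Introduction

For a closed oriented smooth $4$-manifold $M$, put
$$
w(M)=\inf_g\ \frac1{4\pi^2}\int_M|W_+|^2\,d\mu_g .
$$
The integral depends only on the conformal class of $g$. Norms are chosen so that the signature formula reads
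$$
12\pi^2\tau(M)=\int_M\big(|W_+|^2-|W_-|^2\big)\,d\mu_g .
$$
In particular, $w(M)\ge 3\max(\tau(M),0)$. We ask when $M$ carries a conformal class with
$$
\frac1{4\pi^2}\int_M|W_+|^2\,d\mu<\frac13(2\chi+3\tau)(M). \tag{1}
$$

### Previous results

Gursky [G] proved that (1) is impossible if $b_+(M)\neq0$ and the Yamabe constant is positive. LeBrun [L1] proved that it is impossible for conformal classes of symplectic type on del Pezzo surfaces. These results supported Kobayashi's conjecture ([K]; see [L2]) that the standard product metric minimizes the Weyl functional on $S^2\times S^2$, that is, $w(S^2\times S^2)=8/3$. In the other direction, the main theorem of [L2] is the following.

**Theorem A (LeBrun).** *For all sufficiently large $m$, the manifold $m(S^2\times S^2)$ admits conformal classes satisfying (1). So does $m\mathbb{CP}_2\#n\overline{\mathbb{CP}}_2$, if $m$ is sufficiently large and $n/m$ is sufficiently close to $1$.*

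The precise range in [L2, Theorem 1.5] is $\frac45+\varepsilon<\frac nm<2-\varepsilon$ and $m\ge m_0(\varepsilon)$, with no explicit $m_0$. LeBrun's proof, the only one I know of, uses:

- the simply connected complex surfaces of positive signature of Persson–Peters–Xiao and Roulleau–Urzúa;
- the orbifold Aubin–Yau theorem;
- Kronheimer's gravitational instantons;
- Wall's stable classification of $4$-manifolds, and Rokhlin's theorem.

He asks what happens for small $m$, and whether $w(m(S^2\times S^2))$ is positive. (Theorem B of [L2], on almost-Kähler metrics, is an independent result and is not treated here.)

### New results

**Theorem 1.** $w(S^2\times S^2)=0$.

**Corollary 2.**

(a) *For every $m\ge1$ we have $w(m(S^2\times S^2))=0$, so $m(S^2\times S^2)$ admits conformal classes satisfying (1).*

(b) *Let $M=m\mathbb{CP}_2\#n\overline{\mathbb{CP}}_2$, with $m+n\geq1$. Then $w(M)=3\max(m-n,0)$ if $m\ne n$, and $w(M)\le3$ if $m=n$. If $(m,n)\ne(1,1)$, then $M$ admits a conformal class satisfying (1) if and only if*
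$$
m/2\le n\le 5m+3 .
$$

This contains Theorem A, including its precise range. It also disproves Kobayashi's conjecture and answers the two questions above.

The proof uses none of the results in the list, and no differential equation is solved. Apart from the signature formula and the fact that the Fubini–Study metric has $W_-=0$, it needs three textbook facts.

- **(T1)** Two $k$-balls glued along a $(k-1)$-ball in their boundaries form a $k$-ball [Ko, Ch. VI].
- **(T2)** A smooth torus in $S^3$ bounds a solid torus on at least one side (Alexander; see [R, §4C]).
- **(T3)** The blow-up of $\mathbb{CP}_1\times\mathbb{CP}_1$ at one point is the blow-up of $\mathbb{CP}_2$ at two points. Thus $(S^2\times S^2)\#\overline{\mathbb{CP}}_2\cong\mathbb{CP}_2\#2\overline{\mathbb{CP}}_2$.

Throughout, a *ball* is a compact manifold with corners that is diffeomorphic to the standard closed ball after its corners are rounded. A *facet* is a face of codimension one.

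### Sources of the construction

The polyhedron we use is the well-known right-angled polyhedron $P^4$ of [RT, PV]. Ivanšić [I] found a link of five tori in $S^4$ with hyperbolic complement. Martelli [M] recovered it by colouring and Dehn filling $P^4$, and our gluing is a variant of his. Saratchandran [S] found a hyperbolic link of tori in $S^2\times S^2$ by Kirby calculus. Anderson [A] closed up cusps to obtain Einstein metrics when the filling curves are long.

The observation here is that closing a torus cusp costs arbitrarily little Weyl energy *however short the filling curve is*. We do not assume any result of these papers. Everything needed about the polyhedron and the gluing is proved below.

## 2. The polyhedron

Indices lie in $\mathbb Z/5$. Give $\mathbb R^5$, with basis $a_0,\dots,a_4$, the symmetric bilinear form
$$
\langle a_i,a_i\rangle=1,\qquad \langle a_i,a_{i\pm1}\rangle=-1,\qquad \langle a_i,a_{i\pm2}\rangle=0 .
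$$
The eigenvalues of this matrix are $1-2\cos(2\pi k/5)$, so the signature is $(4,1)$. Put $b_i=a_{i+2}+a_{i-2}-a_i$. Then $\langle a_i,b_j\rangle=-\delta_{ij}$.

It follows that the ten *normals* $a_i,b_i$ are unit vectors, and any two of them are orthogonal, except for the pairs
$$
\{a_j,b_j\},\qquad\{a_{j+2},a_{j-2}\},\qquad\{b_{j+1},b_{j-1}\}, \tag{2}
$$
which have product $-1$. For each $j$, these three pairs have the same sum $c_j$, a nonzero null vector.

The vector $p=\sum a_i$ has $\langle p,p\rangle=-5$ and has product $-1$ with every normal. Let $\mathbb H^4$ be the sheet of $\langle x,x\rangle=-1$ containing $p/\sqrt5$, and set
$$
P=\{x\in\mathbb H^4:\ \langle x,a_i\rangle\le0,\ \langle x,b_i\rangle\le0\ \text{ for all } i\}.
$$
Its facets are $A_i=P\cap a_i^\perp$ and $B_i=P\cap b_i^\perp$.

**Symmetries.** The maps
$$
\rho:\ a_i\mapsto a_{i+1},\ \ b_i\mapsto b_{i+1},
\qquad\qquad
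\sigma:\ a_i\mapsto b_{2i},\ \ b_i\mapsto a_{2i}
$$
preserve all products, so they define isometries of $P$.

**Faces.** *A set of facets has a common point if and only if its normals are pairwise orthogonal.* Indeed, no point of $\mathbb H^4$ is orthogonal to a pair (2), because $c_j$ is null. Conversely, if $v_1,\dots,v_k$ are pairwise orthogonal normals, then $p+v_1+\dots+v_k$ is timelike, is orthogonal to each $v_l$, and has negative product with $p$ and with the other normals. In particular, $P$ is right-angled.

**Cusps.** Since $(a_i)$ and $(-b_i)$ are dual bases,
$$
\langle x,x\rangle=-\sum_i\langle x,a_i\rangle\langle x,b_i\rangle .
$$
So a vector $x\ne0$ satisfying the ten inequalities has $\langle x,x\rangle\le0$. If equality holds, then $x$ is orthogonal to at least five normals. These cannot be orthonormal in signature $(4,1)$, so they include a pair (2). Then $x$ is orthogonal to some $c_j$, and is therefore proportional to it. Hence, in the Klein model, the closure of $P$ is a convex polytope that touches the sphere at infinity only at the five points $[c_j]$.

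Put $[c_j]$ at infinity in the upper half-space model, with metric
$$
t^{-2}(dt^2+d\theta^2+dy^2+dz^2).
$$
The six normals in (2) are orthogonal to $c_j$. They give three mutually perpendicular pairs of parallel vertical walls. The other four normals have product $-1$ with $c_j$ and give hemispheres. So, for small $\delta$, the horoball $\langle x,c_j\rangle>-\delta$ meets $P$ in a region
$$
\{\,t>t_j,\quad 0\le\theta\le\alpha_j,\quad (y,z)\in Q_j\,\}.
$$
Here $\theta=0$ on $A_j$ and $\theta=\alpha_j$ on $B_j$. The set $Q_j$ is a rectangle whose sides lie on $A_{j\pm2}$ and $B_{j\pm1}$. Thus *$Q_j$ has exactly one side of each index $i\ne j$.* By dilating the coordinates we arrange that
$$
\alpha_0=\pi/2,\qquad \alpha_1=\alpha_2=\alpha_3=\alpha_4=\pi .
$$

Fix $\delta$ so small that these five regions are disjoint, and remove them from $P$. The remainder $P'$ is compact and is invariant under $\rho$ and $\sigma$. Sliding along the rays from the points $[c_j]$ identifies $P'$ with a Euclidean convex polytope, namely the Klein polytope with five vertices cut off. So all faces of $P'$ are balls.

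## 3. The conformal structures

Fix a smooth function $\beta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For $R\ge1$, give the disc $r\le3R$ the metric
$$
dr^2+f(r)^2d\theta^2,\qquad f(r)=1+(r-1)\,\beta(r/R).
$$
This is a Euclidean disc for $r\le R$ and a flat cylinder for $r\ge2R$. On $[R,2R]$ we have $f\ge1$ and $f''=O(1/R)$. The Gauss curvature $K=-f''/f$ therefore satisfies
$$
\int K^2\,dA=2\pi\int_R^{2R}\frac{(f'')^2}{f}\,dr=O(1/R). \tag{3}
$$

Let $S_j$ be the sector $0\le\theta\le\alpha_j$ of this disc. So $S_0$ is a quarter-disc, and for $j\ne0$, $S_j$ is a half-disc, whose diameter we call $d_j$. Attach the five *caps* $S_j\times Q_j$ to $P'$ along $r=3R$, using the coordinate change $t-t_j=3R-r$. Call the result $X$.

Near the seam, the product metric of a cap is $dt^2+d\theta^2+dy^2+dz^2$, which is conformal to the hyperbolic metric. So $X$ is a compact manifold with corners carrying a smooth conformal structure.

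Each facet $A_i$ or $B_i$ continues into the caps that it meets. For $i\neq0$, the piece $d_i\times Q_i$ joins $A_i$ and $B_i$ into a single smooth facet $F_i$. The continuations $A$ and $B$ of $A_0$ and $B_0$ meet at a right angle, exactly along $\{r=0\}\times Q_0$. Thus $X$ has six facets:
$$
F_1,\quad F_2,\quad F_3,\quad F_4,\quad A,\quad B .
$$

To *double* along a facet means to glue two copies together by the identity on that facet. The two copies of each other facet are then regarded as one facet. The order of successive doublings does not matter. Let $Z_R$ be the closed manifold obtained by doubling $X$ along all six facets. It consists of $64$ copies of $X$.

Near each point of $X$, the hyperbolic or product metric extends to a smooth metric invariant under commuting reflections in the facets through that point. In $P'$ these are hyperbolic reflections, and in the caps they are reflections of $\theta$, $y$ or $z$. So $Z_R$ inherits a smooth conformal structure.

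The Weyl tensor vanishes on the copies of $P'$. A cap is the product of a surface with a flat rectangle, so $|W|^2\le K^2$ there. The rectangles do not depend on $R$, and (3) gives
$$
\int_{Z_R}|W|^2\,d\mu=O(1/R). \tag{4}
$$

## 4. The manifold is $S^2\times S^2$

For $I\subset\{1,2,3,4\}$, write $F_I=\bigcap_{i\in I}F_i$, with $F_\emptyset=X$.

**Lemma 3.** *Each $F_I$ is a ball of dimension $4-|I|$.*

*Proof.* The set $F_I\cap P'$ is a disjoint union of faces of $P'$, and these are balls. They correspond to the *admissible words*: choices of a letter $A$ or $B$ for each $i\in I$ such that the chosen normals contain no pair (2).

Now consider the $j$th cap. Let $q$ be the intersection of the sides of $Q_j$ with indices in $I\setminus\{j\}$, with $q=Q_j$ if there are no such indices. If $q$ is empty, then $F_I$ misses this cap. Otherwise there are two cases.

- If $j\notin I$, then $F_I$ meets the cap in the ball $S_j\times q$. This is attached to one face of $P'$ along the ball $[0,\alpha_j]\times q$. By (T1), the enlarged face is still a ball.
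- If $j\in I$, then $F_I$ meets the cap in $d_j\times q$. This is a $1$-handle joining two faces whose words differ only in place $j$.

Conversely, suppose two admissible words differ only in place $j$. Their other normals are orthogonal to one another and to $c_j=a_j+b_j$. So they define sides of $Q_j$, no two of them opposite, and the $1$-handle is present.

By (T1), it now suffices to show that the following graph is a path. Its vertices are the admissible words, and two words are joined when they differ in exactly one place.

This graph makes sense for any $I\subset\mathbb Z/5$, and its isomorphism type is preserved by $\rho$ and $\sigma$. The maps $i\mapsto i+1$ and $i\mapsto2i$ generate the affine group of $\mathbb Z/5$. That group is transitive on points and on pairs, and hence also on their complements. The case $I=\emptyset$ is trivial, so we may assume $I=\{1,\dots,k\}$ with $1\le k\le4$.

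By (2), a word is then admissible exactly when it has no two adjacent $A$'s and no two $B$'s at distance $2$ or $3$. The graphs are:

| $k$ | graph |
|---|---|
| 1 | $A - B$ |
| 2 | $AB - BB - BA$ |
| 3 | $ABB - ABA - BBA$ |
| 4 | $ABBA$ |

Each is a path. ∎

**Lemma 4.** *$Z_R$ is diffeomorphic to $S^2\times S^2$.*

*Proof.* Double $X$ along $F_1$. For $I\subset\{2,3,4\}$, this replaces $F_I$ by two copies of $F_I$ glued along $F_{I\cup\{1\}}$. By Lemma 3 and (T1), the result is again a ball. So the conclusion of Lemma 3 persists for the remaining indices, and we can repeat the argument with $F_2$, $F_3$ and $F_4$. The manifold $Y$ obtained after these four doublings is therefore a $4$-ball.

The boundary $3$-sphere of $Y$ consists of two facets $U$ and $V$, made of the copies of $A$ and of $B$ respectively. Their common boundary $T$ is the rectangle $Q_0$ doubled along each of its four sides. An interval doubled at each of its two ends is a circle, so $T$ is a torus.

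By (T2), one of $U$ and $V$ is a solid torus. The symmetry $\sigma$ extends over the caps, permutes $F_1,\dots,F_4$, and exchanges $A$ and $B$. It therefore induces a diffeomorphism of $Y$ exchanging $U$ and $V$. So both are solid tori.

Since $H_1(S^3)=0$, the meridians of $U$ and $V$ can be chosen to meet once on $T$. The core of $U$ is thus isotopic to the meridian of $V$, and so is unknotted. Hence $T$ is isotopic to the standard torus in $S^3$. Extending this isotopy over the $4$-ball, and restoring the corner along $T$, gives
$$
(Y;\,U,\,V)\cong(D^2\times D^2;\ S^1\times D^2,\ D^2\times S^1).
$$
Doubling along $U$ gives $S^2\times D^2$, and the last doubling gives $S^2\times S^2$. ∎

Lemma 4 and (4), with $R\to\infty$, prove Theorem 1. ∎

## 5. Connected sums

The next lemma is due to Kobayashi [K]. We include the standard proof.

**Lemma 5.** $w(M\#N)\le w(M)+w(N)$.

*Proof.* In normal coordinates at a point, write a given metric as $g=g_{\rm eucl}+h$, with $h=O(|x|^2)$. The metrics $g_\epsilon=g-\beta(|x|/\epsilon)\,h$ are flat near that point. As $\epsilon\to0$ they converge uniformly to $g$ and stay bounded in $C^2$, so their curvatures stay bounded. They agree with $g$ outside a set of volume $O(\epsilon^4)$. Hence their integrals $\int|W_+|^2d\mu$ converge to that of $g$.

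Make this modification on both $M$ and $N$. A punctured flat ball is conformal to a round half-cylinder $S^3\times[0,\infty)$. Truncate the two cylinders and glue them together. This gives a conformal class on $M\#N$ for which $\int|W_+|^2d\mu$ is the sum of the two integrals. ∎

*Proof of Corollary 2.* (a) Theorem 1 and Lemma 5 give $w(m(S^2\times S^2))=0$, while $2\chi+3\tau=4+4m>0$.

(b) The Fubini–Study metric and the signature formula give $w(\mathbb{CP}_2)=3$ and $w(\overline{\mathbb{CP}}_2)=0$. Applying (T3) and its orientation reverse repeatedly, we obtain
$$
M\cong
\begin{cases}
m(S^2\times S^2)\ \#\ (n-m)\overline{\mathbb{CP}}_2, & m<n,\\
n(S^2\times S^2)\ \#\ (m-n)\mathbb{CP}_2, & m>n,\\
(m-1)(S^2\times S^2)\ \#\ \mathbb{CP}_2\ \#\ \overline{\mathbb{CP}}_2, & m=n.
\end{cases}
$$
By Theorem 1 and Lemma 5, $w(M)$ is at most $0$, $3(m-n)$ and $3$ in these three cases. The first two bounds are equalities, because $w\ge3\max(\tau,0)$.

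Finally, $(2\chi+3\tau)(M)=4+5m-n$. So a class satisfying (1) exists exactly when
$$
3w(M)<4+5m-n .
$$
For $m<n$, this says $n\le5m+3$. For $m>n$, it says $9(m-n)<4+5m-n$, that is, $m\le2n$. For $m=n\ge2$, it holds because $9<4+4m$. ∎

This proves Theorem A in full.

**Remarks.** The infimum in Theorem 1 is not attained, since by Kuiper's theorem [Ku] the only closed simply connected conformally flat $4$-manifold is $S^4$. There is no conflict with [G] or [L1]: those theorems show that, for large $R$, our conformal classes have neither positive Yamabe constant nor symplectic type. The argument does not decide whether (1) can hold on $\mathbb{CP}_2\#\overline{\mathbb{CP}}_2$, a case that Theorem A does not cover either.
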